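\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{\sc Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Ricci curvature and generators of fundamental groups}
\author{Claude}
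\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of a closed $n$-manifold with $\Ric\geq0$ can be generated by $5n$ elements, and that its first Betti number over any field is less than $3.69\,n$. Earlier bounds were exponential in $n$ for $\sec\geq0$, and not explicit for $\Ric\geq0$. The main tool is a volume comparison inequality for the powers of the augmentation ideal of the group ring. We also give an elementary proof, with explicit constants, of the finite generation theorem of Kapovitch and Wilking.
\end{abstract}

\maketitle

\section{Introduction}

Over the \emph{real numbers}, the effect of nonnegative curvature on first homology has been understood since Bochner~\cite{bochner}: a closed $n$-manifold with $\Ric\geq0$ has $b_1(M,\R)\leq n$, as is the case for the torus. Weitzenb\"ock formulae detect much more curvature than this. By a theorem of Bettiol and Mendes~\cite{BM}, their curvature terms on symmetric tensors of all degrees characterize $\sec\geq0$. However, harmonic forms do not detect \emph{torsion}, and they give no information on a finite fundamental group. The purpose of this paper is to prove estimates of the same order as Bochner's for homology with arbitrary coefficients, and for the fundamental group itself.

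Gromov~\cite{gromov78} showed that if $\sec\geq0$, then $\pi_1(M)$ is generated by a number of elements that is at most exponential in $n$. He later bounded all Betti numbers, over any field, and conjectured that their sum is largest for the torus~\cite{gromov81}. Under the weaker hypothesis $\Ric\geq0$, the existence of a bound on the number of generators is a theorem of Kapovitch and Wilking~\cite{KW}, see also~\cite{BGT}. Their proof goes by contradiction, using the theory of Cheeger and Colding~\cite{CC}, and does not give a value for the bound. We are not aware of any earlier subexponential estimate, even for $\sec>0$. Our first result shows that the correct order of growth is linear.

\begin{mainthm}\label{thm:A}
If $M$ is a closed $n$-manifold with $\Ric\geq0$, then $\pi_1(M)$ can be generated by $5n$ elements. The same holds if $\Ric\cdot\diam(M)^2\geq-\varepsilon(n)$, for some $\varepsilon(n)>0$. If $M$ is complete and $\Ric\geq0$, then every finitely generated subgroup of $\pi_1(M)$ can be generated by $9n$ elements.
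\end{mainthm}

The torus shows that these bounds are optimal up to the numerical factor. In the noncompact case, $\pi_1(M)$ itself need not be finitely generated, by the counterexample of Bru\`e, Naber, and Semola~\cite{BNS} to the Milnor Conjecture.

Theorem~\ref{thm:A} is deduced from a version of Bochner's theorem in positive characteristic. For each prime $p$, define $c_p>1$ by
\begin{equation}\label{eq:cp}
2^{1/c_p}=\max_{0\leq t\leq1}\frac{1+t}{1+t^p}.
\end{equation}
These numbers decrease to $1$ as $p\to\infty$, and $c_2<3.69$, $c_3<2.41$, $c_5<1.76$.

\begin{mainthm}\label{thm:B}
Let $M$ be a complete $n$-manifold and $p$ be a prime.
\begin{enumerate}[\rm (i)]
\item If $M$ is closed and $\Ric\geq0$, then $b_1(M,\F_p)\leq c_p\,n$. Moreover,
\[
b_1(M,\F_p)\leq n\quad\text{ if }\quad p\geq 2(n+1)\log(3n+3).
\]
\item If $\Ric\geq0$, then $b_1(M,\F_p)\leq 2c_p\,n$.
\item If $M$ is closed, with diameter $D$ and $\Ric\geq-(n-1)\kappa^2$, then
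\[
b_1(M,\F_p)\leq 7n\,(1+\kappa D)\,e^{(n-1)\kappa D},
\]
and $b_1(M,\F_p)<4n$ if $(n-1)\kappa D\leq\frac1{20}$.
\end{enumerate}
\end{mainthm}

Estimates like (iii) for real coefficients are due to Gromov and Gallot, see~\cite{gromov-book,gallot}. The degree one analogue of Gromov's conjecture predicts that $b_1(M,\F_p)\leq n$ for all $p$. We obtain this sharp bound only for the primes specified in (i), see Remark~\ref{rem:limits}, and we prove nothing about higher Betti numbers.

As in the characterization of $\sec\geq0$ in~\cite{BM}, the key is to consider all symmetric powers at once. Here they are the symmetric powers of $H_1(M,\F_p)$, which appear inside a group ring. Given a finitely generated group $A$ and a field $\F$, let $I\subset\F A$ be the augmentation ideal, and consider the \emph{Hilbert series}
\begin{equation}\label{eq:hilbert}
H_A(t)=\sum_{k=0}^\infty\dim_\F\big(I^k/I^{k+1}\big)\,t^k\in[1,\infty],\qquad 0<t<1.
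\end{equation}
Although it is defined without reference to a metric, it obeys a doubling inequality.

\begin{mainthm}\label{thm:C}
Let $M$ be a closed $n$-manifold with $\Ric\geq0$, and let $A$ be a quotient of $\pi_1(M)$. Then, over any field,
\[
H_A(t)\leq 2^n\,H_A(t^2),\qquad 0<t<1.
\]
More generally, if $M$ has diameter $D$ and $\Ric\geq-(n-1)\kappa^2$, then $H_A(t/q)\leq 2^nq\,H_A(t^2)$, where $q=e^{(n-1)\kappa D/2}$.
\end{mainthm}

The constant $2^n$ is sharp, see Example~\ref{ex:abelian}. To prove Theorem~\ref{thm:C}, we assign to each minimizing geodesic in the universal cover a \emph{level}, which measures how many times it can be shortened in $M$. Levels are superadditive under subdivision, and their generating function is $H_A$. The inequality then follows by cutting geodesics in half. The use of powers of $I$ is inspired by the polynomial method of Croot, Lev, and Pach~\cite{CLP} and Ellenberg and Gijswijt~\cite{EG}, in its group ring formulation~\cite{petrov,BCCGU}. Counting by means of the volume of a set of midpoints goes back to the geometry of numbers and to Danzer and Gr\"unbaum~\cite{DG}, and our averaging over pairs of points resembles the segment inequality of~\cite{CC}.

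The simplest instance of this argument needs no group ring. It gives an effective form of the finite generation theorem of Kapovitch and Wilking~\cite[Thm.~3]{KW}, using only the Bishop--Gromov inequality.

\begin{mainthm}\label{thm:D}
Let $M$ be a complete $n$-manifold with $\Ric\geq-(n-1)\kappa^2$.
\begin{enumerate}[\rm (i)]
\item If $M$ is closed, with diameter $D$, then $\pi_1(M)$ is generated by fewer than $2^{n+1}\cosh^{n-1}(\kappa D)$ elements.
\item For all $o\in M$ and $r>0$, the subgroup of $\pi_1(M,o)$ generated by loops of length at most $r$ is generated by fewer than $2\cdot5^n\,e^{3(n-1)\kappa r}$ elements.
\end{enumerate}
\end{mainthm}

For $n=2$, the exponential rate in (i) cannot be improved, since there are hyperbolic surfaces of genus $g$ and diameter $(1+o(1))\log g$, see~\cite{BCP}.

Finally, our arguments apply to actions that are not free.

\begin{maincor}\label{cor:E}
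A finite group of isometries of a complete $n$-manifold $M$ with $\Ric\geq0$ can be generated by $8n$ elements, and by $4n$ elements if $M$ is closed.
\end{maincor}

Section~\ref{sec:midpoints} collects the facts about midpoints that are used throughout, and Theorem~\ref{thm:D} is proved in Section~\ref{sec:explicit}. Levels are introduced in Section~\ref{sec:levels}, which contains the proof of Theorem~\ref{thm:C}. Theorem~\ref{thm:B} is deduced in Section~\ref{sec:betti}. Up to this point, no results are needed beyond volume comparison. In Section~\ref{sec:linear}, we combine Theorem~\ref{thm:B} with two known theorems to obtain Theorem~\ref{thm:A} and Corollary~\ref{cor:E}.

\subsection*{Conventions}
Manifolds are smooth, connected, Riemannian, without boundary, and of dimension $n\geq2$. We write $d$ for the distance, $B(o,r)$ for open balls, and $\dd x$ for the volume measure. The constant $\kappa$ is nonnegative, and logarithms are natural. The least number of generators of a group $G$ is denoted by $\rk G$. The augmentation ideal $I\subset\F A$ is spanned by the elements $1-a$, $a\in A$, and $I^0=\F A$. If $0<t<1$, we set $t^\infty=0$.

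\section{Midpoints and volume comparison}\label{sec:midpoints}

In Sections~\ref{sec:midpoints} to \ref{sec:levels}, $X$ is a complete $n$-manifold with $\Ric\geq-(n-1)\kappa^2$, and $\Gamma\subset\Iso(X)$ is a discrete subgroup. Thus $\Gamma$ is countable, and the set $\{\gamma\in\Gamma: d(x,\gamma y)\leq L\}$ is finite for all $x,y\in X$ and $L>0$. The main example is the action of $\pi_1(M)$ on the universal cover of $M$.

\subsection{Averaging over pairs}
The fixed point set of a nontrivial isometry has measure zero, so $\Gamma$ acts freely on an invariant set of full measure. Fix a Borel fundamental domain $\mathcal F$ for this free action. For a $\Gamma$-invariant Borel set $U\subset X$, let $v(U)=\vol(U\cap\mathcal F)$. For all Borel functions $\varphi\geq0$,
\begin{equation}\label{eq:unfold}
\int_U\varphi(y)\,\dd y=\int_{U\cap\mathcal F}\sum_{\gamma\in\Gamma}\varphi(\gamma y)\,\dd y.
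\end{equation}
If $\Phi\geq0$ is a Borel function on $X\times X$, invariant under the diagonal action, we set
\begin{equation}\label{eq:pairs}
\mathcal I_U(\Phi)=\int_{U\cap\mathcal F}\int_U\Phi(x,y)\,\dd y\,\dd x=\int_{U\cap\mathcal F}\int_{U\cap\mathcal F}\sum_{\gamma\in\Gamma}\Phi(x,\gamma y)\,\dd y\,\dd x.
\end{equation}
Since $\Phi(x,\gamma y)=\Phi(\gamma^{-1}x,y)$, the number $\mathcal I_U(\Phi)$ does not change if $\Phi(x,y)$ is replaced with $\Phi(y,x)$.

A pair $(x,y)\in X\times X$ is called \emph{generic} if the numbers $d(x,\gamma y)$, $\gamma\in\Gamma$, are pairwise distinct, and no $\gamma y$ lies in the cut locus of $x$.

\begin{lemma}\label{lem:generic}
Almost every pair is generic.
\end{lemma}

\begin{proof}
Cut loci have measure zero, and for almost every $x$ the points $\gamma^{-1}x$ are pairwise distinct. It thus suffices to show that $Z=\{y: d(x_1,y)=d(x_2,y)\}$ has measure zero if $x_1\neq x_2$. At a point $y\in Z$ outside the cut loci of $x_1$ and $x_2$, both distance functions are smooth. Their gradients are different, as otherwise $x_1$ and $x_2$ would be reached from $y$ by the same geodesic at the same time. Hence $Z$ is a smooth hypersurface near $y$.
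\end{proof}

If $y$ is not in the cut locus of $x$, let $m(x,y)=m(y,x)$ be the midpoint of the unique minimizing geodesic between them. Note that $m(\gamma x,\gamma y)=\gamma\, m(x,y)$. Curvature enters through the following form of Bishop's inequality, in which
\[
w(r)=\cosh(\kappa r/2)^{1-n}.
\]

\begin{lemma}\label{lem:bishop}
For all $x\in X$ and all Borel functions $\varphi\geq0$,
\[
\int_X\varphi\big(m(x,y)\big)\,w\big(d(x,y)\big)\,\dd y\leq2^n\int_X\varphi(z)\,\dd z.
\]
\end{lemma}

\begin{proof}
In polar coordinates at $x$, write the volume measure as $J(r,\theta)\,\dd r\,\dd\theta$, where $0<r<c(\theta)$ and $c(\theta)$ is the cut distance. Bishop's inequality states that $J(r,\theta)/\sinh^{n-1}(\kappa r)$ is nonincreasing in $r$, with $\sinh(\kappa r)$ replaced by $r$ if $\kappa=0$. Therefore $w(r)J(r,\theta)\leq2^{n-1}J(r/2,\theta)$. The map $m(x,\cdot)$ is given by $(r,\theta)\mapsto(r/2,\theta)$, so the claim follows from the substitution $r=2s$.
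\end{proof}

\subsection{Shortcuts}
The set of \emph{shortcuts} of a pair $(x,y)$ is
\[
\Sh(x,y)=\{\gamma\in\Gamma: d(x,\gamma y)<d(x,y)\},
\]
and the pair is \emph{reduced} if it has no shortcuts. Clearly,
\begin{equation}\label{eq:shsym}
\Sh(y,x)=\Sh(x,y)^{-1},\qquad\Sh(\gamma x,\gamma y)=\gamma\Sh(x,y)\gamma^{-1}.
\end{equation}
A reduced pair has $d(x,y)\leq\diam(X/\Gamma)$. If $(x,y)$ is generic, then $(x,\gamma y)$ is reduced for exactly one $\gamma\in\Gamma$. By \eqref{eq:unfold}, for every invariant Borel set $U$ and almost every $x$,
\begin{equation}\label{eq:dirichlet}
\vol\{z\in U:(x,z)\text{ is reduced}\}=v(U).
\end{equation}

The next observation says that shortcuts of two consecutive pieces of a geodesic can be taken separately or together.

\begin{lemma}\label{lem:shortcuts}
Suppose $z$ lies on a minimizing geodesic from $x$ to $y$. If $\alpha\in\Sh(x,z)$ and $\beta\in\Sh(z,y)$, then $\alpha,\beta,\alpha\beta\in\Sh(x,y)$.
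\end{lemma}

\begin{proof}
For all $g,h\in\Gamma$, we have $d(x,ghy)\leq d(x,gz)+d(z,hy)$. If $(g,h)$ is one of $(\alpha,1)$, $(1,\beta)$, or $(\alpha,\beta)$, then the right-hand side is strictly less than $d(x,z)+d(z,y)=d(x,y)$.
\end{proof}

\section{Explicit bounds on the number of generators}\label{sec:explicit}

We now prove Theorem~\ref{thm:D}. The short generators of Gromov~\cite{gromov78} are loops at one point. Instead, we use geodesics between two different points, and average over both. For a generic pair $(x,y)$ and $L>0$, let
\[
T_L=\{\gamma\in\Gamma: d(x,\gamma y)\leq L\}.
\]
Let $E_L=E_L(x,y)$ be the set of $\gamma\in T_L$ such that at least one of the pairs $(x,z)$ and $(z,\gamma y)$ is reduced, where $z=m(x,\gamma y)$.

\begin{proposition}\label{prop:generate}
Suppose $T_L$ is nonempty, and let $s_0$ be the element of $T_L$ that minimizes $d(x,\gamma y)$. Then $s_0\in E_L$ and $T_L\subset\Gamma' s_0$, where $\Gamma'$ is the subgroup generated by the $|E_L|-1$ elements $ss_0^{-1}$, $s\in E_L\setminus\{s_0\}$.
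\end{proposition}

\begin{proof}
Let $\gamma\in T_L\setminus E_L$ and $z=m(x,\gamma y)$. There exist $\alpha\in\Sh(x,z)$ and $\beta\in\Sh(z,\gamma y)$. By Lemma~\ref{lem:shortcuts}, the elements $\alpha\gamma$, $\beta\gamma$, and $\alpha\beta\gamma$ all move $y$ strictly closer to $x$ than $\gamma$ does. In particular, $\gamma\neq s_0$, so $s_0\in E_L$. Moreover,
\[
\gamma=(\beta\gamma)\,(\alpha\beta\gamma)^{-1}\,(\alpha\gamma).
\]
The coset $\Gamma's_0$ contains $E_L$ and is closed under the operation $(a,b,c)\mapsto ab^{-1}c$. By induction on $d(x,\gamma y)$, it contains the finite set $T_L$.
\end{proof}

\begin{proposition}\label{prop:count}
Let $U,U'\subset X$ be invariant Borel sets with $0<v(U)<\infty$, such that $m(x,y)\in U'$ whenever $x,y\in U$ and $d(x,y)\leq L$. Then there is a generic pair $(x,y)\in U\times U$ with
\[
|E_L(x,y)|\leq2^{n+1}\cosh^{n-1}(\kappa L/2)\,\frac{v(U')}{v(U)}.
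\]
\end{proposition}

\begin{proof}
Let $\Phi(x,y)=1$ if $d(x,y)\leq L$ and $(x,m(x,y))$ is reduced, and $\Phi(x,y)=0$ otherwise. By \eqref{eq:shsym},
\[
|E_L(x,y)|\leq\sum_{\gamma\in\Gamma}\big(\Phi(x,\gamma y)+\Phi(\gamma y,x)\big).
\]
By the symmetry of \eqref{eq:pairs}, the integral of $|E_L|$ over $(U\cap\mathcal F)^2$ is at most $2\,\mathcal I_U(\Phi)$. Apply Lemma~\ref{lem:bishop} to the indicator function of $\{z\in U':(x,z)\text{ is reduced}\}$. Together with \eqref{eq:dirichlet}, this gives $w(L)\,\mathcal I_U(\Phi)\leq2^nv(U)v(U')$. Thus the mean value of $|E_L|$ satisfies the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $X$ be the universal cover of $M$. For (i), let $\Gamma=\pi_1(M)$. Reduced pairs have distance at most $D$, so $E_L=E_{2D}$ for all $L\geq2D$. By Proposition~\ref{prop:generate}, we have $\Gamma=\Gamma's_0$, and hence $\rk\Gamma<|E_{2D}(x,y)|$ for every generic pair. The claim follows from Proposition~\ref{prop:count} with $U=U'=X$ and $L=2D$.

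For (ii), let $\Gamma$ be the subgroup in question, and denote also by $o$ a lift of the base point. Then $\Gamma$ is generated by elements $g$ with $d(o,go)\leq r$. Apply Proposition~\ref{prop:count} with
\[
L=3r,\qquad U=\Gamma\cdot B(o,r),\qquad U'=\Gamma\cdot B(o,5r/2).
\]
The number $|E_L(x,y)|$ depends only on the orbits of $x$ and $y$, so we may assume that $x,y\in B(o,r)$. Then $T_L$ contains the identity and all the above generators. By Proposition~\ref{prop:generate}, it follows that $s_0\in\Gamma'$ and $\Gamma'=\Gamma$, so $\rk\Gamma<|E_L(x,y)|$.

The numbers $v(U)$ and $v(U')$ are volumes of concentric balls in the complete manifold $X/\Gamma$. Since $\sinh(\lambda s)\leq\lambda e^{(\lambda-1)s}\sinh s$ for $\lambda\geq1$ and $s\geq0$, the Bishop--Gromov inequality gives $v(U')/v(U)\leq(5/2)^ne^{3(n-1)\kappa r/2}$. Using $\cosh s\leq e^s$, we conclude that $|E_L(x,y)|\leq2\cdot5^ne^{3(n-1)\kappa r}$.
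\end{proof}

\section{Augmentation ideals and levels}\label{sec:levels}

In this section, we refine the distinction between reduced and nonreduced pairs, and prove Theorem~\ref{thm:C}. Fix a field $\F$ and a surjective homomorphism $\rho\colon\Gamma\to A$ onto a finitely generated group. Let $I\subset\F A$ be the augmentation ideal. Since $A$ is finitely generated, each quotient $\F A/I^k$ is finite-dimensional.

\subsection{The level of a pair}
Let $W(x,y)\subset\F A$ be the linear span of $\rho(\Sh(x,y))$. The \emph{level} of $(x,y)$ is
\[
\ell(x,y)=\sup\big\{k\geq0: 1\in W(x,y)+I^k\big\}\in\{0,1,2,\dots,\infty\}.
\]
Each condition $\ell\geq k$ is certified by finitely many strict inequalities between distances, so it is open. In particular, $\ell$ is Borel. Conjugation by elements of $A$ and the linear extension of $a\mapsto a^{-1}$ both preserve $I^k$. Thus, by \eqref{eq:shsym},
\[
\ell(x,y)=\ell(y,x)=\ell(\gamma x,\gamma y).
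\]
Note also that $\ell(x,y)=0$ if and only if $(x,y)$ is reduced, because $1\notin I$, while $1-\rho(\gamma)\in I$ for all $\gamma$.

\begin{lemma}\label{lem:super}
If $z$ lies on a minimizing geodesic from $x$ to $y$, then
\[
\ell(x,y)\geq\ell(x,z)+\ell(z,y).
\]
In particular, if $X/\Gamma$ has finite diameter $D$, then $d(x,y)\leq(\ell(x,y)+1)D$.
\end{lemma}

\begin{proof}
Suppose that $a\in W(x,z)$ and $b\in W(z,y)$ satisfy $1-a\in I^j$ and $1-b\in I^k$. The triangle inequality in the proof of Lemma~\ref{lem:shortcuts} shows that $a$, $b$, and $ab$ belong to $W(x,y)$. Since
\[
1-(a+b-ab)=(1-a)(1-b)\in I^{j+k},
\]
we have $\ell(x,y)\geq j+k$. For the last claim, if $d(x,y)>jD$, divide a minimizing geodesic from $x$ to $y$ into $j$ equal pieces. None of them is reduced, so $\ell(x,y)\geq j$.
\end{proof}

The level of an individual pair depends on the metric. However, the number of points of each level in a generic orbit does not.

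\begin{lemma}\label{lem:census}
If $(x,y)$ is generic and $0<t<1$, then $\sum_{\gamma\in\Gamma}t^{\ell(x,\gamma y)}=H_A(t)$.
\end{lemma}

\begin{proof}
List the elements of $\Gamma$ as $\gamma_1,\gamma_2,\dots$, in order of strictly increasing $d(x,\gamma_iy)$. Then $\Sh(x,\gamma_iy)\,\gamma_i=\{\gamma_1,\dots,\gamma_{i-1}\}$. Multiplying on the right by $\rho(\gamma_i)$, we see that $\ell(x,\gamma_iy)\geq k$ if and only if
\[
\rho(\gamma_i)\in\operatorname{span}\{\rho(\gamma_1),\dots,\rho(\gamma_{i-1})\}+I^k.
\]
The elements $\rho(\gamma_i)$ span $\F A$. Hence those with $\ell(x,\gamma_iy)<k$ form a basis of $\F A/I^k$, as $i$ varies. It follows that exactly $\dim I^k/I^{k+1}$ indices $i$ have $\ell(x,\gamma_iy)=k$.
\end{proof}

\subsection{The doubling inequality}
We now combine these lemmas with volume comparison.

\begin{proposition}\label{prop:doubling}
Let $0<t<1$.
\begin{enumerate}[\rm (i)]
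\item If $X/\Gamma$ is compact, with diameter $D$, and $q=e^{(n-1)\kappa D/2}$, then
\[
H_A(t/q)\leq2^nq\,H_A(t^2).
\]
\item If $\Gamma$ is finite and $\kappa=0$, then $H_A(t)\leq4^nH_A(t^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U,U'$ be invariant Borel sets such that $m(x,y)\in U'$ for $x,y\in U$, and $v(U)$, $v(U')$ are positive and finite. Set
\[
\Phi(x,y)=t^{\ell(x,y)}\,w\big(d(x,y)\big),\qquad\Psi(x,y)=t^{2\ell(x,m(x,y))}\,w\big(d(x,y)\big).
\]
By Lemma~\ref{lem:super}, writing $z=m(x,y)$,
\[
t^{\ell(x,y)}\leq t^{\ell(x,z)}\,t^{\ell(y,z)}\leq\tfrac12\big(t^{2\ell(x,z)}+t^{2\ell(y,z)}\big).
\]
That is, $2\Phi(x,y)\leq\Psi(x,y)+\Psi(y,x)$, and hence $\mathcal I_U(\Phi)\leq\mathcal I_U(\Psi)$. For almost every $x\in U$, Lemma~\ref{lem:bishop}, formula \eqref{eq:unfold}, and Lemma~\ref{lem:census} give
\[
\int_U\Psi(x,y)\,\dd y\leq2^n\int_{U'}t^{2\ell(x,z)}\,\dd z=2^nH_A(t^2)\,v(U').
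\]
Therefore,
\begin{equation}\label{eq:main}
\mathcal I_U(\Phi)\leq2^nH_A(t^2)\,v(U)\,v(U').
\end{equation}

For (i), take $U=U'=X$. If $\ell(x,y)$ is finite, then by Lemma~\ref{lem:super},
\[
w\big(d(x,y)\big)\geq e^{-(n-1)\kappa d(x,y)/2}\geq q^{-\ell(x,y)-1}.
\]
Thus $\Phi\geq q^{-1}(t/q)^\ell$ everywhere. By \eqref{eq:pairs} and Lemma~\ref{lem:census}, we obtain $\mathcal I_X(\Phi)\geq q^{-1}H_A(t/q)\,v(X)^2$, and (i) follows from \eqref{eq:main}.

For (ii), fix $o\in X$, and let $c$ be the diameter of the orbit $\Gamma o$. Given $R>0$, take $U=\Gamma\cdot B(o,R)$ and $U'=\Gamma\cdot B(o,2R+c)$. Two points of $U$ are at distance less than $2R+c$, so their midpoint lies in $U'$. Since $w\equiv1$, we have $\mathcal I_U(\Phi)=H_A(t)\,v(U)^2$. Moreover, by the Bishop--Gromov inequality,
\[
\frac{v(U')}{v(U)}=\frac{\vol U'}{\vol U}\leq\frac{\vol B(o,2R+2c)}{\vol B(o,R)}\leq\Big(2+\frac{2c}R\Big)^n.
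\]
The claim follows from \eqref{eq:main} by letting $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply Proposition~\ref{prop:doubling} (i) to the action of $\Gamma=\pi_1(M)$ on the universal cover of $M$.
\end{proof}

\begin{example}\label{ex:abelian}
If $A=\Z^b$, then $I^k/I^{k+1}\cong\Sym^k\F^b$ and $H_A(t)=(1-t)^{-b}$. Thus $H_A(t)/H_A(t^2)=(1+t)^b$, which tends to $2^b$ as $t\to1$. Hence Theorem~\ref{thm:C} is sharp for flat tori, and it implies Bochner's inequality $b_1(M,\R)\leq n$.
\end{example}

\section{Betti numbers in positive characteristic}\label{sec:betti}

We prove Theorem~\ref{thm:B} by applying the above to $A=(\Z/p)^b$ and $\F=\F_p$. If $a_1,\dots,a_b$ is a basis of $A$ and $u_i=a_i-1$, then
\[
\F_pA=\F_p[u_1,\dots,u_b]/(u_1^p,\dots,u_b^p),\qquad I=(u_1,\dots,u_b).
\]
Counting monomials, we obtain
\begin{equation}\label{eq:elementary}
H_A(t)=(1+t+\dots+t^{p-1})^b,\qquad\frac{H_A(t)}{H_A(t^2)}=\Big(\frac{1+t}{1+t^p}\Big)^b.
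\end{equation}

\begin{proposition}\label{prop:prank}
Let $X$ be a complete $n$-manifold with $\Ric\geq0$, and let $\Gamma\subset\Iso(X)$ be a discrete subgroup that surjects onto $(\Z/p)^b$. If $X/\Gamma$ is compact, then $b\leq c_p\,n$. If $\Gamma$ is finite, then $b\leq2c_p\,n$.
\end{proposition}

\begin{proof}
Insert \eqref{eq:elementary} in Proposition~\ref{prop:doubling}, and choose the value $0<t<1$ at which the maximum in \eqref{eq:cp} is attained. This gives $2^{b/c_p}\leq2^n$ and $2^{b/c_p}\leq4^n$, respectively.
\end{proof}

The numerical bounds for $c_2$, $c_3$, and $c_5$ in the Introduction are obtained by taking $t=\sqrt2-1$, $t=\frac12$, and $t=\frac35$, respectively.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Any $b$ linearly independent classes in $H^1(M,\F_p)$ define a surjection $\pi_1(M)\to(\Z/p)^b$, and hence a connected covering of $M$ with deck group $(\Z/p)^b$. Proposition~\ref{prop:prank}, applied to this covering, proves (ii) and the first claim in (i).

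For the second claim in (i), let $N=n+1$ and $t=1-\frac1{2N}$. The assumption on $p$ gives $t^p\leq e^{-p/(2N)}\leq\frac1{3N}$. Moreover, $-\log(1-\frac1{4N})\leq\frac1{4N-1}\leq\frac2{7N}$. Thus
\[
N\log\frac{1+t}{1+t^p}\geq N\log2-\tfrac27-\tfrac13>n\log2.
\]
It follows that $c_p\,n<N$, so $b_1(M,\F_p)\leq n$.

For (iii), let $b=b_1(M,\F_p)$ and $h(t)=1+t+\dots+t^{p-1}$. By Theorem~\ref{thm:C} and \eqref{eq:elementary},
\begin{equation}\label{eq:negative}
b\,\log\frac{h(t/q)}{h(t^2)}\leq n\log2+\log q.
\end{equation}
Take $t=\frac1{2q}$, and set $a=t^2\leq\frac14$, so that $t/q=2a$. Then
\[
\frac{h(t/q)}{h(t^2)}\geq(1+2a)(1-a)\geq1+\frac a2,\qquad\log\Big(1+\frac a2\Big)\geq\frac{4a}9=\frac1{9q^2}.
\]
Hence $b\leq9q^2(n\log2+\log q)\leq7n(1+\kappa D)e^{(n-1)\kappa D}$.

Finally, suppose $(n-1)\kappa D\leq\frac1{20}$. Then $\log q\leq\frac1{40}$, and for $t=\frac25$ we have $t/q>0.39$. The ratio $h(t/q)/h(t^2)$ is at least $1.39/1.16$ if $p=2$, and at least $(1+0.39+0.39^2)\cdot0.84$ if $p\geq3$. In both cases, its logarithm exceeds $0.18$. By \eqref{eq:negative}, we have $0.18\,b\leq n\log2+\frac1{40}<0.72\,n$, that is, $b<4n$.
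\end{proof}

\begin{remark}\label{rem:limits}
Proposition~\ref{prop:prank} does not assume that the action is free. Half-period translations and coordinate reflections define an effective isometric action of $(\Z/2)^{2n}$ on the flat torus $\R^n/\Z^n$. Thus $c_2$ cannot be replaced in that proposition by any number smaller than $2$. A proof that $b_1(M,\F_2)\leq n$ would have to use the freeness of the deck action, which our averaging argument does not detect.
\end{remark}

\section{Linear bounds on the number of generators}\label{sec:linear}

It remains to pass from elementary abelian quotients to generators. By the Burnside Basis Theorem, a finite $p$-group $P$ surjects onto $(\Z/p)^{\rk P}$. For general finite groups, we use the following result, proved independently by Guralnick~\cite{guralnick} and Lucchini~\cite{lucchini}. Its proof relies on the classification of finite simple groups.

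\begin{theorem}\label{thm:GL}
If every Sylow subgroup of a finite group $G$ can be generated by $r$ elements, then $\rk G\leq r+1$.
\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Let $G\subset\Iso(M)$ be finite, and apply Proposition~\ref{prop:prank} to each Sylow subgroup $P\subset G$. Since $c_p\leq c_2<4$, we obtain $\rk P\leq8n-1$, and $\rk P\leq4n-1$ if $M$ is closed. The conclusion follows from Theorem~\ref{thm:GL}.
\end{proof}

For infinite groups, we also need the generalized Margulis Lemma of Kapovitch and Wilking~\cite[Thm.~1]{KW}, in the following form.

\begin{theorem}\label{thm:KW}
There are constants $0<\varepsilon_0(n)<1$ and $C(n)\in\mathbb N$ such that, if $M$ is a complete $n$-manifold with $\Ric>-(n-1)$ and $o\in M$, then the image of $\pi_1(B(o,\varepsilon_0),o)$ in $\pi_1(M,o)$ has a subgroup of index at most $C$ that admits a subnormal series of length at most $n$ with cyclic factors.
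\end{theorem}

Note that every subgroup of a group with such a series can be generated by $n$ elements.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
First, let $M$ be closed, and rescale it to have diameter $D=\varepsilon_0/2$. If $\varepsilon(n)$ is small enough, then the hypothesis gives $\Ric\geq-(n-1)\kappa^2$ for some $\kappa<1$ such that
\begin{equation}\label{eq:small}
(n-1)\,\kappa\cdot2\,C!\,D\leq\tfrac1{20}.
\end{equation}
By Theorem~\ref{thm:KW}, passing to the normal core, $\pi_1(M)$ has a normal subgroup $N$ of index at most $C!$ with $\rk N\leq n$. Let $P$ be a Sylow $p$-subgroup of $G=\pi_1(M)/N$, and let $M_P\to M$ be the covering that corresponds to the preimage of $P$ in $\pi_1(M)$. The connected manifold $M_P$ is covered by at most $C!$ closed balls of radius $D$, so its diameter is at most $2\,C!\,D$. By \eqref{eq:small} and Theorem~\ref{thm:B} (iii),
\[
\rk P\leq b_1(M_P,\F_p)\leq4n-1.
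\]
Theorem~\ref{thm:GL} gives $\rk G\leq4n$, and hence $\rk\pi_1(M)\leq\rk G+\rk N\leq5n$.

Second, let $M$ be complete with $\Ric\geq0$, and let $\Gamma\subset\pi_1(M,o)$ be finitely generated. After rescaling, we may assume that $\Gamma$ is generated by loops contained in $B(o,\varepsilon_0)$. By Theorem~\ref{thm:KW}, there is a normal subgroup $N\subset\Gamma$ of finite index with $\rk N\leq n$. The finite group $\Gamma/N$ acts freely and isometrically on $\widetilde M/N$, where $\widetilde M$ is the universal cover of $M$. By Corollary~\ref{cor:E}, we have $\rk(\Gamma/N)\leq8n$, and hence $\rk\Gamma\leq9n$.
\end{proof}

\begin{remark}
For closed manifolds with $\Ric\geq0$, Theorem~\ref{thm:KW} is not needed. By the work of Cheeger and Gromoll~\cite{CG}, $\pi_1(M)$ has a normal subgroup $N\cong\Z^k$ of finite index, with $k\leq n$, and Corollary~\ref{cor:E} applies to the action of $\pi_1(M)/N$ on the closed manifold $\widetilde M/N$. The constant $\varepsilon(n)$ in Theorem~\ref{thm:A} is the only constant in our main results that is not explicit.
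\end{remark}

\end{document}
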